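\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{thmint}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pg}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Exc}{Exc}

\title{Degree growth of primitive rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
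Let $f$ be a dominant rational self-map of a projective variety of any dimension in characteristic zero, and suppose that $f$ preserves no fibration. We prove that $\deg(f^n)$ is comparable to $\lambda_1(f)^n$, unless $f$ is \'etale in codimension one on a model whose regular functions are constant. This proves the strong form of Silverman's conjecture on degree growth for these maps, with no assumption on the other dynamical degrees. For endomorphisms of affine varieties there is no exception. The estimate is uniform: in fixed dimension, such maps with $1<\lambda_1(f)\le\Lambda$ form a bounded family up to birational conjugacy. The proof is a geometric counterpart of the reduction theory of lattices.
\end{abstract}

\maketitle

\section*{Introduction}

Fix an algebraically closed field $\kk$ of characteristic zero, a normal projective variety $X$ of dimension $d$ over $\kk$, and a dominant rational map $f\colon X\dashrightarrow X$. Given a big and nef divisor $H$, we write
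\[
\deg_H(f)=(f^*H\cdot H^{d-1}),\qquad \lambda_1(f)=\lim_{n\to\infty}\deg_H(f^n)^{1/n},
\]
where the product is computed on a resolution of $f$. Up to constants, the sequence $\deg_H(f^n)$ is submultiplicative and depends only on the birational conjugacy class of $f$ (\cite{DS05,Tru20,Dan20}). The ratio $\deg_H(f^n)/\lambda_1(f)^n$ is therefore bounded from below. It need not be bounded from above: for the skew product $(x,y)\mapsto(x^2,xy^2)$ it grows linearly. Following questions of Hasselblatt and Propp \cite{HP07}, Silverman conjectured for maps of $\Pg^d$ that its order of growth is always an integer $\ell$. The strong form of his conjecture reads
\begin{equation}\label{eq_silverman}
\deg_H(f^n)\asymp n^\ell\,\lambda_1(f)^n,\qquad \ell\in\Z_{\ge0},
\end{equation}
see \cite[Conjecture 2]{Sil14} and the comments following it.

This paper is about the geometric origin of the factor $n^\ell$. The map $f$ is \emph{primitive} if it preserves no fibration, that is, if no field $\kk\subsetneq F\subsetneq\kk(X)$ algebraically closed in $\kk(X)$ satisfies $f^*F\subset F$. An \emph{\'etale model} of $f$ is a smooth quasi-projective variety $U$ birational to $X$ such that $f\colon U\dashrightarrow U$ is defined and \'etale at every point of codimension one. We say that $f$ is \emph{exceptional} if it has an \'etale model with $\Oc(U)=\kk$. Automorphisms of projective varieties and isogenies of abelian varieties are the basic examples.

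\begin{thmint}\label{thm_A}
Let $f\colon X\dashrightarrow X$ be a primitive dominant rational map. Assume that $f$ is not exceptional, or that $f$ is birationally conjugate to an endomorphism of an affine variety. Then there is a constant $C>0$ such that for all $n\ge0$:
\[
C^{-1}\lambda_1(f)^n\le\deg_H(f^n)\le C\,\lambda_1(f)^n .
\]
\end{thmint}

In particular, a polynomial self-map of $\mathbb{A}^d$ for which $\deg(f^n)/\lambda_1(f)^n$ is unbounded preserves a fibration. The same holds for a birational map whose iterates contract an unbounded number of divisors (Remark~\ref{rem_noetale}).

For birational maps of surfaces, a polynomial factor forces an invariant fibration by the work of Gizatullin \cite{Giz80} and Diller--Favre \cite{DF01}. For polynomial maps of the plane this is due to Favre and Jonsson \cite{FJ11}, and monomial maps were treated in \cite{JW11,Lin12}. For general maps, purely exponential growth was known under the gap condition $\lambda_1(f)^2>\lambda_2(f)$, where $\lambda_i(f)$ is the $i$-th dynamical degree. This was proved by Boucksom, Favre and Jonsson \cite{BFJ08} for surfaces and by Dang and Favre \cite{DF21} in all dimensions. Without a gap, the best result is the recent bound $\deg_H(f^n)=O(n^{2d-2}\lambda_1(f)^n)$ of Hu \cite{Hu26}, which leaves the integrality of the exponent open. Theorem~\ref{thm_A} needs no gap.

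On a suitable model, the constant depends only on $d$ and on a bound for $\lambda_1(f)$.

\begin{thmint}\label{thm_B}
For every $d$ and $\Lambda$ there is a constant $C$ with the following property. Any map $f$ as in Theorem~\ref{thm_A} with $1<\lambda_1(f)\le\Lambda$ is birationally conjugate to a self-map $g$ of a hypersurface of degree at most $C$ in $\Pg^{d+1}$ such that for all $n\ge0$:
\[
\deg_{\Oc(1)}(g^n)\le C\,\lambda_1(f)^n .
\]
\end{thmint}

Blanc and Cantat \cite{BC16} proved that a plane Cremona map with $\lambda_1>1$ is conjugate to a map whose degree is bounded in terms of $\lambda_1$. Theorem~\ref{thm_B} is an analogue in all dimensions which also covers non-invertible maps. As in their work, boundedness and semicontinuity imply a descending chain condition: for fixed $d$ and $i$, the dynamical degrees $\lambda_i(f)$ of these maps form a well-ordered set (Proposition~\ref{prop_wellorder}).

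An arbitrary map can be cut into primitive pieces. If $f$ preserves a fibration with function field $F$, it induces a map on the base. After extending $f^*$ to $\overline F$, it also induces a map on the geometric generic fibre. The latter is \emph{twisted}, in the sense that it acts on its field of constants by an automorphism (see \cite{AX26}). Repeating this operation, we obtain a finite list of primitive twisted maps, which we call a list of \emph{primitive factors} of $f$. We prove Theorems~\ref{thm_A} and~\ref{thm_B} for twisted maps, and deduce the following.

\begin{thmint}\label{thm_C}
Let $f$ be a dominant rational self-map such that $\deg_H(f^n)/\lambda_1(f)^n$ is unbounded. Then any list of primitive factors of $f$ contains either two factors with first dynamical degree $\lambda_1(f)$, or an exceptional factor with first dynamical degree $\lambda_1(f)$.
\end{thmint}

For an exceptional map, \eqref{eq_silverman} reduces to linear algebra as long as the boundary of the \'etale model supports no non-zero movable class (Proposition~\ref{prop_exceptional}). We do not prove Silverman's conjecture in full. It remains open when several primitive factors have dynamical degree $\lambda_1(f)$, and when the only such factor is exceptional with a movable class on its boundary.

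\medskip

Let us describe the method on an integer matrix $A$ of spectral radius $\lambda$ which preserves no proper non-zero rational subspace. For $\rho$ slightly larger than $\lambda$, choose a norm on $\R^d$ for which $\|A\|\le\rho$. Two consecutive successive minima of $\Z^d$ differ by a factor at most $\rho$, since otherwise the short vectors would span an invariant subspace. In a reduced basis, $A$ thus becomes a matrix $A_\rho$ such that the entries of $A_\rho^n$ are at most $C\rho^n$, with $C$ independent of $\rho$. There are finitely many possibilities for $A_\rho$. One of them occurs for $\rho$ arbitrarily close to $\lambda$, so that $\|A^n\|=O(\lambda^n)$. Deriving semisimplicity from finiteness is an idea that goes back to Tate \cite{Tat66}.

For a rational map, the norm becomes a big and nef divisor $L$ on a birational model with $f^*L\le\rho L$, and the successive minima become Seshadri constants, as in \cite{AI20}. Finiteness is replaced by the basis theorem for difference equations. The difficult point is to find a short lattice vector. Here this means a non-constant rational function of bounded degree with respect to an adjoint divisor such as $K+2L$. In the affine case we obtain it by rounding $L$ along the boundary. When there is no \'etale model, we obtain it from logarithmic forms with poles on the critical divisors of a bounded number of iterates. This requires a uniform bound on a Picard number (Theorem~\ref{thm_rank}), which we derive from Birkar's theorems on Fano type fibrations.

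\subsection*{Organization of the paper}
Section~\ref{sec_div} fixes the notation. In \S\ref{sec_bounded}, we reduce Theorems~\ref{thm_A} and~\ref{thm_B} to the construction of divisor classes with four properties. Seshadri constants are estimated in \S\ref{sec_seshadri}, and this suffices for the affine case, treated in \S\ref{sec_affine}. Section~\ref{sec_picard} contains the bound on Picard numbers and involves no dynamics. Theorems~\ref{thm_A} and~\ref{thm_B} are proved in \S\ref{sec_dyn}, and Theorem~\ref{thm_C} in \S\ref{sec_semi}.

\section{Divisor classes}\label{sec_div}

\subsection{Conventions}

From now on, a \emph{self-map} $f$ of $X$ is a field endomorphism $f^*$ of $\kk(X)$ which restricts to an automorphism $\sigma$ of $\kk$. Equivalently, it is a dominant rational map from $X$ to its conjugate $X^\sigma$. Conjugation preserves intersection numbers and canonical divisors, so $f$ acts on divisors and curves in the usual way. We write $\lambda=\lambda_1(f)$.

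A \emph{model} is a smooth projective variety with function field $\kk(X)$; the letter $X$ may denote any model. A \emph{class} is a numerical class of $\R$-divisors on some model, identified with its pullbacks to higher models. Intersection numbers, volumes, nefness and the functorial pullback $f^*$ make sense for classes. We write $\alpha\le\beta$ when $\beta-\alpha$ is pseudo-effective, and we denote by $\alpha_X$ the pushforward of $\alpha$ to the model $X$. If $\alpha$ is nef, then $\alpha\le\alpha_X$ by the negativity lemma. Hence, for a nef class $\alpha$ and a class $N$ defined on $X$:
\begin{equation}\label{eq_trace}
\alpha\le N\iff\alpha_X\le N.
\end{equation}
For $\alpha$ nef and $\beta$ big and nef, we have Siu's inequality (\cite[\S2.2]{Laz04}):
\[
\alpha\le d\,\frac{(\alpha\cdot\beta^{d-1})}{(\beta^d)}\,\beta .
\]
As in \cite{Dan20}, it shows that $\deg_H(f^n)\ge c\lambda^n$ for some $c>0$. It also shows that replacing $H$ by another big and nef class changes $\deg_H(f^n)$ by a bounded factor. In Theorem~\ref{thm_A}, only the upper bound has to be proved.

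If $\Gamma$ is a covering family of integral curves, $(\alpha\cdot\Gamma)$ is computed on the strict transform of a general member. It is non-negative when $\alpha\ge0$.

\subsection{Almost invariant classes}

\begin{lem}\label{lem_L}
Let $H$ be big and nef and let $\rho>\lambda$. For $m$ large, the class $L=\sum_{n=0}^{m-1}\rho^{-n}f^{n*}H$ satisfies $f^*L\le\rho L$.
\end{lem}

\begin{proof}
We have $\rho L-f^*L=\rho(H-\rho^{-m}f^{m*}H)$. This is pseudo-effective for $m$ large by Siu's inequality.
\end{proof}

On any model $X$, the class $K_X-(f^{n*}K_X)_X$ is represented by the ramification divisor of $f^n$. This divisor is effective, and its components are the prime divisors at whose generic point $f^n$ is not \'etale. So the first assumption of the next lemma always holds for $D=0$.

\begin{lem}\label{lem_adjoint}
Let $D$ be an effective divisor and $L$ a big and nef class on a model $X$, and let $\rho\ge1$. Assume that
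\begin{equation}\label{eq_setup}
\big(f^{n*}(K_X+D)\big)_X\le K_X+D\ \text{ for all }n,\qquad f^*L\le\rho L,\qquad K_X+D+L\ge0 .
\end{equation}
Then $N=K_X+D+2L$ is big, and $(f^{n*}N)_X\le2\rho^nN$ for all $n\ge 0$.
\end{lem}

\begin{proof}
We have $N\ge L$ and $(f^{n*}N)_X\le K_X+D+2\rho^nL$. The difference between $2\rho^nN$ and this last class is $(2\rho^n-1)(K_X+D+L)+L\ge0$.
\end{proof}

We shall also use a standard consequence of Mori theory.

\begin{lem}\label{lem_mori}
Let $L$ be a big and nef $\Q$-divisor on a model $X$. If $K_X+L$ is not pseudo-effective, there is a covering family of rational curves $\Gamma$ with $(L\cdot\Gamma)\le2d$.
\end{lem}

\begin{proof}
Choose $B\sim_\Q L$ with $(X,B)$ klt. By \cite{BCHM10}, there is a birational contraction from $X$ to a $\Q$-factorial Mori fibre space $X'\to Y$ for $K_X+B$. On a general fibre $F$, the pushforward $L'$ of $L$ is numerically equivalent to $-sK_F$ with $0<s<1$. By \cite[Theorem 5]{MM86}, $F$ is covered by rational curves of $L'$-degree at most $2d$. Finally, $L\le L'$ by the negativity lemma.
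\end{proof}

\section{Bounded models}\label{sec_bounded}

\subsection{Finite determination}

On a hypersurface of $\Pg^{d+1}$, degrees are taken with respect to $\Oc(1)$.

\begin{prop}\label{prop_finite}
Fix $d$ and a sequence of real numbers $(D_n)_{n\ge0}$. There is an integer $n_0$ with the following property. If a self-map $f$ of an integral hypersurface $X\subset\Pg^{d+1}$ satisfies $\deg(f^n)\le D_n$ for $0\le n\le n_0$, then it does so for all $n$.
\end{prop}

\begin{proof}
The inequalities for $n=0,1$ bound the degree of $X$. By the Khovanskii--Teissier inequalities, they also bound the degree of the graph of $f\colon X\dashrightarrow X^\sigma$. Dominant rational maps between integral hypersurfaces satisfying these bounds are parametrized, through the Chow points of their graphs, by a scheme $S$ of finite type over $\Q$. After stratifying $S$, we may assume that it is affine, that the sources and targets form flat families, and that the universal map is defined and \'etale on an open set meeting every fibre.

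Let $S_n\subset S^n$ be the closed set of composable $n$-tuples. The degree of the composition is a constructible function on $S_n$ by generic flatness. It does not increase under specialization, because the graph of the special map is a component of the flat limit of the generic graph. Hence the locus $Z_n\subset S_n$ where it is at most $D_n$ is closed.

Let $s\in S(\kk)$ represent $f$. Then $\deg(f^n)\le D_n$ if and only if $(s,\sigma s,\dots,\sigma^{n-1}s)\in Z_n$. As $n$ varies, these conditions form a system of algebraic difference equations over $\Q$ in the finitely many coordinates of $s$. By the Ritt--Raudenbush basis theorem \cite{RR39}, such a system has a finite subsystem with the same solutions in every difference field.
\end{proof}

\subsection{Reduced classes}

Fix $\Lambda\ge\lambda$. In Sections~\ref{sec_bounded}, \ref{sec_seshadri}, \ref{sec_affine} and~\ref{sec_dyn}, the letter $\rho$ denotes a rational number with $\lambda<\rho\le\Lambda+1$. A positive constant is \emph{uniform} if it depends only on $d$ and $\Lambda$. In particular, it does not depend on $\rho$.

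\begin{defi}\label{defi_reduced}
A class $N$ on a model $X$ is \emph{$(\rho,c)$-reduced} if:
\begin{enumerate}
\item[(i)] $(f^{n*}N)_X\le2\rho^nN$ for all $n\ge0$;
\item[(ii)] $K_X\le N$;
\item[(iii)] $\vol(N)\le c$;
\item[(iv)] there is a non-constant $\varphi\in\kk(X)$ whose polar divisor on $X$ is $\le cN$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem_indep}
If $f$ is primitive and $\varphi\in\kk(X)$ is not constant, then $\varphi,f^*\varphi,\dots,f^{(d-1)*}\varphi$ are algebraically independent over $\kk$.
\end{lem}

\begin{proof}
If $f^{j*}\varphi$ is algebraic over $\kk(\varphi,\dots,f^{(j-1)*}\varphi)$, the algebraic closure of this field in $\kk(X)$ is invariant. It is different from $\kk$, so $j\ge d$.
\end{proof}

\begin{prop}\label{prop_criterion}
Let $f$ be primitive. Suppose that a $(\rho,c)$-reduced class exists for every $\rho$, with $c$ uniform. Then $f$ satisfies the conclusions of Theorems~\ref{thm_A} and~\ref{thm_B}.
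\end{prop}

\begin{proof}
Fix $\rho$ and take $X,N,\varphi$ as in the definition. By (i) and \eqref{eq_trace}, a nef class $\alpha\le tN$ satisfies $f^{n*}\alpha\le2t\rho^nN$. Therefore
\[
A=\sum_{j=0}^{d-1}f^{j*}\varphi^*\Oc_{\Pg^1}(1)\le c_1N,
\]
with $c_1$ uniform. On a model $W$ over $X$, the divisor $A$ is basepoint free, and it is big by Lemma~\ref{lem_indep}. Its Seshadri constant at a general point is at least one, so $|K_W+(2d+1)A|$ defines a birational map (\cite[\S5.1]{Laz04}). Let $M$ be the pullback of the hyperplane class by this map. It is nef and $M_X\le K_X+(2d+1)A_X$, so $M\le c_2N$ with $c_2$ uniform. We get for all $n$:
\[
\big((M+\rho^{-n}f^{n*}M)^d\big)\le(3c_2)^d\vol(N).
\]
Hence $\deg_M(f^n)\le C\rho^n$ for all $n\ge0$, with $C$ uniform. After a general linear projection, $M$ is the hyperplane class of a hypersurface in $\Pg^{d+1}$ birational to $X$.

Now apply Proposition~\ref{prop_finite} to $D_n=2C\lambda^n$, and choose $\rho$ such that $\rho^{n_0}\le2\lambda^{n_0}$. On the hypersurface attached to this $\rho$, the inequality $\deg(f^n)\le2C\lambda^n$ holds for $n\le n_0$, hence for all $n$.
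\end{proof}

\section{Seshadri constants}\label{sec_seshadri}

\subsection{Pointed families}

A \emph{pointed family} $\Gamma$ is a family of integral curves $\Gamma_s\subset X$ with marked points $x_s\in\Gamma_s$, parametrized by a variety $S$, such that $s\mapsto x_s$ is dominant. Its \emph{ratio} with respect to a class $M$ is $(M\cdot\Gamma)/\mult_{x_s}\Gamma_s$ for $s$ general. These notions do not depend on the model. Any covering family becomes pointed by marking a general point. Finitely many pointed families are \emph{generating} if every rational function which is constant on their general members lies in $\kk$.

The next lemma is a form of the multiplicity estimate of \cite{Cam92,KMM92}. Its relation with Seshadri constants and fibrations is due to Nakamaye \cite{Nak03} and Hwang--Keum \cite{HK03}, and the proof uses the differentiation method of \cite{EKL95}.

\begin{lem}\label{lem_mult}
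Let $M$ be a $\Q$-divisor on $X$ and let $t>0$. If there are generating pointed families of ratio at most $t$, then $\vol(M)\le((d+1)t)^d$.
\end{lem}

\begin{proof}
Let $S$ be the disjoint union of the parameter spaces. We shrink it so that the family is flat, the multiplicity is locally constant, and $S\to X$ is smooth. We work with points in an algebraically closed field $\Omega$ of infinite transcendence degree over $\kk$.

Call a closed set $Z\subset X_\Omega$ \emph{saturated} if $x_s\in Z$ implies $\Gamma_s\subset Z$. Since $S\times_XZ\to Z$ is open, it is enough to check this for $x_s$ in a dense open subset of $Z$. Intersections of saturated sets are saturated, so each point $x$ lies in a smallest saturated set $R_x$.

We claim that $R_x=X_\Omega$ when $x$ is generic over $\kk$. The assignment $x\mapsto R_x$ commutes with $\mathrm{Aut}(\Omega/\kk)$, so $R_x$ is defined over $\kk(x)$ and its dimension is the same for all generic $x$. It is irreducible, because the components of a saturated set are saturated. Thus $R_y=R_x$ for every $y\in R_x$ which is generic over $\kk$. If $R_x\ne X_\Omega$, then $R_x$ is not defined over $\kk$. A ratio of its Chow coordinates then gives a non-constant $\varphi\in\kk(X)$ with $\varphi(y)=\varphi(x)$ for all such $y$. Taking $s$ generic, $x=x_s$ and $y$ generic on $\Gamma_s$, we contradict the generating assumption. This proves the claim.

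Suppose that $\vol(M)>((d+1)t)^d$, and let $x$ be generic. For $p$ large and divisible, put $m=\lceil pt\rceil$. Let $V_j\subset H^0(X,pM)\otimes\kk(x)$ be the space of sections vanishing at $x$ to order at least $jm$, and let $Z_j$ be its base locus. Counting jets shows that $V_{d+1}\neq0$. The sets $Z_1\subset\dots\subset Z_{d+1}$ contain $x$ and have dimension less than $d$. So two of them, $Z_j$ and $Z_{j+1}$, share an irreducible component $Z$ through $x$.

A derivation of $\kk(x)/\kk$ lowers the order of vanishing at $x$ by at most one. Hence the derivatives of order at most $m$ of any $u\in V_{j+1}$ lie in $V_j$, and vanish on $Z$. Viewed in $X\times X$, the variety $Z$ contains the diagonal, so it dominates both factors. By \cite[Lemma 2.1]{EKL95}, the multiplicity along $Z$ can be computed on a general fibre of either projection. It follows that $\mult_Zu>m\ge pt$. By B\'ezout's theorem, $u$ vanishes on $\Gamma_s$ whenever $x_s\in Z$, so that $\Gamma_s\subset Z_{j+1}$. If $x_s$ lies on no other component of $Z_{j+1}$, then $\Gamma_s\subset Z$. Thus $Z$ is saturated, which contradicts the claim.
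\end{proof}

\subsection{Consequences of primitivity}

The image $f(\Gamma)$ of a pointed family is a pointed family, with marked points $f(x_s)$. Since $f$ is \'etale at a general point, the multiplicity at the marked point does not decrease. So if $M$ is nef and $f^*M\le\tau M$, the ratio of $f(\Gamma)$ is at most $\tau$ times that of $\Gamma$.

\begin{lem}\label{lem_generate}
If $f$ is primitive, then $\Gamma,f(\Gamma),\dots,f^{d-1}(\Gamma)$ are generating for every pointed family $\Gamma$.
\end{lem}

\begin{proof}
Let $F_j$ be the field of functions which are constant along $\Gamma,\dots,f^j(\Gamma)$. It is algebraically closed in $\kk(X)$. We have $F_0\ne\kk(X)$, $F_{j+1}\subset F_j$ and $f^*F_{j+1}\subset F_j$. If $F_{j+1}=F_j$, this field is invariant and so equals $\kk$. The transcendence degree therefore drops at each step until it vanishes, and $F_{d-1}=\kk$.
\end{proof}

\begin{prop}\label{prop_seshadri}
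Let $f$ be primitive, let $D$ and $L$ satisfy \eqref{eq_setup}, and put $N=K_X+D+2L$.
\begin{enumerate}
\item[(i)] There is an ample $\Q$-divisor $M\le N$ on a model over $X$ for which every pointed family has ratio at least $c\vol(N)^{1/d}$, with $c$ uniform.
\item[(ii)] If $K_X+D+\frac23L$ is not pseudo-effective, then $\vol(N)$ is uniformly bounded.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Fujita approximation, there is an ample $\Q$-divisor $M\le N$ on a model $W$ over $X$ with $(M^d)\ge\vol(N)/2$. Lemma~\ref{lem_adjoint} and \eqref{eq_trace} give $f^*M\le2\rho N$, hence
\[
d\,(f^*M\cdot M^{d-1})\le\big((M+f^*M)^d\big)\le2(3\rho)^d(M^d).
\]
By Siu's inequality, $f^*M\le\tau M$ with $\tau=2(3\rho)^d$. If some pointed family has ratio $t$, Lemmas~\ref{lem_generate} and~\ref{lem_mult} yield $(M^d)^{1/d}\le(d+1)\tau^{d-1}t$.

(ii) We have $K_X+\frac12N\le\frac32(K_X+D+\frac23L)$, so $K_W+\frac12M$ is not pseudo-effective. Lemma~\ref{lem_mori} provides a pointed family of ratio at most $4d$, and (i) applies.
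\end{proof}

\section{Affine case}\label{sec_affine}

\subsection{Rounding along the boundary}

\begin{thm}\label{thm_affine}
Let $f$ be primitive. Let $U$ be a smooth quasi-projective variety birational to $X$ with $\Oc(U)\ne\kk$, such that every iterate $f^n\colon U\dashrightarrow U$ is defined in codimension one. Then either $\deg_H(f^n)$ is bounded, or $f$ satisfies the assumption of Proposition~\ref{prop_criterion}.
\end{thm}

This applies to any \'etale model with $\Oc(U)\neq\kk$. It also applies to an endomorphism of an affine variety $Y$: take for $U$ a resolution of $Y$, and use the valuative criterion of properness for $U\to Y$.

\begin{proof}
Since $U$ is normal, $f^*$ preserves $\Oc(U)$. Pick a non-constant $p\in\Oc(U)$, and let $H$ be the pullback of the hyperplane at infinity by $(p,f^*p,\dots,f^{(d-1)*}p)\colon U\to\mathbb{A}^d\subset\Pg^d$. It is nef, and big by Lemma~\ref{lem_indep}.

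Fix $\rho$ and define $L$ by Lemma~\ref{lem_L}. Each $f^{n*}H$ comes from a morphism $U\to\mathbb{A}^d$. So there is a smooth compactification $X$ of $U$, with simple normal crossing boundary $D$, on which $L$ is an effective $\Q$-divisor supported on $D$. The pullback by $f^n$ of a logarithmic volume form has at most simple poles, and it has no pole along a divisor of $U$. Hence $(f^{n*}(K_X+D))_X\le K_X+D$ for all $n$.

If $K_X+D$ is big, then $H\le t(K_X+D)$ for some $t>0$. Then $(f^{n*}H)_X\le t(K_X+D)$ for all $n$, and the degrees are bounded. Assume from now on that $K_X+D$ is not big.

Let $t_0\ge0$ be minimal with $K_X+D+t_0L\ge0$. For $t$ slightly larger than $t_0$, the volume of $K_X+D+2tL$ is uniformly bounded. This follows from Proposition~\ref{prop_seshadri}.(ii) if $t_0>0$, and from the continuity of the volume if $t_0=0$. This volume tends to infinity with $t$. So after replacing $L$ by $tL$ for a suitable rational $t>t_0$, condition \eqref{eq_setup} holds and $N=K_X+D+2L$ satisfies
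\[
1\le\vol(N)\le c_1,
\]
with $c_1$ uniform. Conditions (i)--(iii) of Definition~\ref{defi_reduced} are met, and it remains to find $\varphi$.

Let $M$ and $c$ be given by Proposition~\ref{prop_seshadri}.(i), with $M$ ample on $W$. The Seshadri constant of $M$ is at least $c$ at the geometric generic point, hence larger than $c/2$ on a dense open set. Choose a uniform integer $m$ with $(m-1)c/2>d+1$, and consider the integral divisor
\[
I=m(K_X+D)+\lceil2mL\rceil\ge mN\ge mM .
\]
On $W$ we can write $I\equiv(m-1)M+E$ with $E$ effective. At a general point outside $E$, the Seshadri constant of $(m-1)M$ exceeds $d+1$. By Nadel vanishing, $K_W+I$ separates $1$-jets at this point, so $h^0(X,K_X+I)\ge2$. Since $L$ is supported on $D$, we have
\[
K_X+I\le(m+1)(K_X+D)+2mL\le(m+1)N .
\]
The ratio of two independent sections of $K_X+I$ is the required function.
\end{proof}

\section{Picard numbers}\label{sec_picard}

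In this section all boundaries are effective $\Q$-divisors. We identify prime divisors over a variety with their valuations. We write $A_X(v)$ for the log discrepancy of $v$ with respect to $(X,0)$.

\subsection{Fano type fibrations}

A \emph{$(d,r,\epsilon)$-Fano type fibration} consists of a projective $\epsilon$-lc pair $(V,B)$ of dimension $d$ and a contraction $\pi\colon V\to Z$ such that $-K_V$ is big over $Z$ and $K_V+B\sim_\Q\pi^*G$. One also requires $A-G$ to be ample for some very ample divisor $A$ on $Z$ with $(A^{\dim Z})\le r$. The map $\pi$ may be constant or birational. We use three results of Birkar.

\begin{thm}[{\cite[Theorems 1.3 and 1.4]{Bir22}, \cite[Theorem 1.1]{Bir23}}]\label{thm_birkar}
Fix $d$, $r$ and $\epsilon>0$.
\begin{enumerate}
\item[(i)] The pairs $(V,\Delta)$, where $(V,B)\to Z$ is a $(d,r,\epsilon)$-Fano type fibration and $\Delta$ is a reduced divisor along which $B$ has coefficients at least $1/2$, are log bounded.
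\item[(ii)] There is $t>0$ such that $(V,B+tP)$ is klt for every such fibration and every effective $\Q$-Cartier divisor $P$ with $\pi^*A+B-P$ pseudo-effective.
\item[(iii)] There is $\delta=\delta(d,\epsilon)>0$ with the following property. Let $(V,B)$ be $\epsilon$-lc of dimension $d$, and let $V\to Z$ be a contraction such that $K_V+B\sim_\Q0$ over $Z$ and $-K_V$ is big over $Z$. Then on every birational model over $Z$, the discriminant of the canonical bundle formula has coefficients at most $1-\delta$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem_extract}
Fix $d$, $r$ and $\epsilon>0$. For every small enough $\eta>0$ there is $r'$ with the following property. Let $(V,B)\to Z$ be a $(d,r,\epsilon)$-Fano type fibration with $V$ $\Q$-factorial. Then there is a birational morphism $\mu\colon V'\to V$, with $V'$ projective and $\Q$-factorial, which extracts exactly the exceptional divisors of log discrepancy at most $1+\eta$. The Picard number of $V'$ is at most $r'$. In some projective embedding, the degrees of $V'$ and of $\mu_*^{-1}B+\Exc(\mu)$ are at most $r'$.
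\end{lem}

\begin{proof}
Here ``bounded'' means bounded in terms of $d,r,\epsilon$. Add to $B$ half of a general member of $|\pi^*A|$ and apply Theorem~\ref{thm_birkar}.(i). We get a very ample divisor $H$ on $V$ with $(H^d)$ and $(H^{d-1}\cdot\pi^*A)$ bounded. Replace $H$ by $H+\pi^*A$; its volume stays bounded by Siu's inequality. Now $H-(K_V+B)$ is ample. As $K_V+2dH$ is nef by the cone theorem, $(2d+1)H-B$ is ample too.

By a general projection to a hypersurface, the singular locus of $V$ lies in a divisor $Q\in|mH|$ with $m$ bounded. Put $P=B+Q$. We apply Theorem~\ref{thm_birkar}.(ii) to the identity of $V$ and halve the threshold. This gives a rational $t>0$, depending only on $d,r,\epsilon$, such that $(V,B+tP)$ is $\epsilon/2$-lc.

Let $\eta\le\min(1/2,t/4)$, and let $v$ be exceptional with log discrepancy at most $1+\eta$ for $(V,B)$. If its centre lies in the singular locus, then $v(Q)\ge1$. Otherwise $A_V(v)\ge2$, so $v(B)\ge1/2$. In both cases its log discrepancy for $(V,B+tP)$ is at most $1-t/4$. There are finitely many such $v$, and they can be extracted by \cite[Corollary 1.4.3]{BCHM10}.

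The crepant pullback $B'$ of $B+tP$ dominates $\mu^{-1}_*B+\frac t4\Exc(\mu)$ coefficientwise, and $(V',B')\to V$ is a Fano type fibration with bounded data. By the first paragraph, $V'$ carries a very ample divisor $H'$ of bounded volume with $(2d+1)H'-B'$ ample. This bounds the degrees. The Picard number is bounded because $V'$ lies in a bounded family.
\end{proof}

\subsection{A uniform bound}

We say that $(X,B)$ is \emph{$\epsilon$-terminal} if $X$ is smooth and projective, the coefficients of $B$ are at most $1-\epsilon$, and all exceptional divisors have log discrepancy at least $1+\epsilon$. The last condition is automatic when $B$ has smooth support. Indeed, the log discrepancy of an exceptional $v$ is then at least $\max(1+\epsilon,\epsilon A_X(v))$. For a model $W$ over $X$, we denote by $B_W$ the strict transform of $B$.

A \emph{free curve} on $W$ is the geometric generic fibre $C$ of a smooth projective family of connected curves $\mathcal C\to S$, endowed with a smooth morphism $\mathcal C\to W$ which does not contract the fibres. Such a curve avoids every closed subset of $W$ of codimension two, and it is transverse to every prime divisor of $W$. It has non-negative degree on pseudo-effective classes. Its normal sheaf is globally generated, so $(K_W\cdot C)\le2g(C)-2$.

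\begin{thm}\label{thm_rank}
Fix $d$, $\epsilon>0$ and $c>0$. There is a constant $r$ with the following property. Let $(X,B)$ be an $\epsilon$-terminal pair of dimension $d\ge1$, with $B$ big and $K_X+B\ge0$. Assume that there are generating families of rational curves of $(K_X+B)$-degree at most $c$. Then there are a model $W$ over $X$ with $(W,B_W)$ $\epsilon$-terminal, a reduced divisor $T$ on $W$, and a free curve $C$ on $W$ such that:
\begin{enumerate}
\item[(i)] $T\le r(K_W+B_W)$ and $\rk\Pic(W\setminus T)\le r$;
\item[(ii)] $g(C)\le r$, $(B_W\cdot C)\le r$, and $C$ meets every prime divisor not contained in $T$.
\end{enumerate}
\end{thm}

Only (i) will be used later; (ii) makes the induction work.

\begin{proof}
We argue by induction on $d$. We write $x\lesssim y$ when $x\le\kappa y$ for a constant $\kappa$ depending only on $d,\epsilon,c$.

\medskip
\textbf{Step 1}: We may assume that $K_X+B$ is not big.

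Let $t\le1$ be minimal with $K_X+tB\ge0$. It is rational by \cite{BCHM10}. If $\Gamma$ is one of the given families and $k=-(K_X\cdot\Gamma)\ge2$, then $k\le t(B\cdot\Gamma)\le t(k+c)$. Thus $t\ge2/(2+c)$, and it is enough to treat the pair $(X,tB)$.

\medskip
\textbf{Step 2}: We pass to a minimal model.

By \cite{BCHM10}, the pair has a $\Q$-factorial good minimal model $(X_1,B_1)$. So there is a contraction $\pi\colon X_1\to Y$ with $\dim Y<d$ and $K_{X_1}+B_1\sim_\Q\pi^*G$, where $G$ is ample. The pair $(X_1,B_1)$ is $\epsilon$-lc and $-K_{X_1}$ is big over $Y$.

Let $a(v)$ be the log discrepancy for $(X_1,B_1)$. Let $b(v)$ be the coefficient of $v$ in $B$, taken to be zero if $v$ is exceptional over $X$. Put $e(v)=a(v)-1+b(v)$. This number is non-negative, and it vanishes for divisors on $X_1$. In the rest of the proof, $W$ denotes a model dominating $X$ and $X_1$ on which $B_W$ has smooth support. We have
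\begin{equation}\label{eq_E}
K_W+B_W\sim_\Q\pi^*G+E,\qquad E=\sum_{v\subset W}e(v)\,v .
\end{equation}
If $Y$ is a point, which is the case when $d=1$, we go directly to Step 5.

\medskip
\textbf{Step 3}: We apply the induction hypothesis to the base.

We write $v|w$ when $v$ restricts on $\kk(Y)$ to a multiple $m_vw$ of the divisorial valuation $w$, with $m_v\ge1$. Set
\[
\alpha(w)=\min_{v|w}\frac{a(v)}{m_v},\qquad \beta(w)=\min_{v|w}\frac{e(v)}{m_v}\le\alpha(w).
\]
Since $(W,B_W)$ is $\epsilon$-terminal, the second minimum is attained on any $W$ which maps to a model containing $w$. If $w$ is a divisor on $Y$, then $\beta(w)=0$.

The canonical bundle formula \cite{Amb04} provides a nef $\Q$-class $M$ such that on all sufficiently high models $Y'$ of $Y$:
\[
G\sim_\Q K_{Y'}+\Delta+M,\qquad \Delta=\sum_{w\subset Y'}(1-\alpha(w))\,w=\Delta^+-\Delta^- .
\]
Here $\Delta^\pm$ are the positive and negative parts, and $\alpha$ is the log discrepancy function of $(Y',\Delta)$. By Theorem~\ref{thm_birkar}.(iii), $\alpha\ge\delta$ for a rational $\delta\in(0,1/2]$ depending only on $d,\epsilon$. As soon as $\Delta^+$ has smooth support, we have
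\begin{equation}\label{eq_alpha}
\alpha(w)\ge\max(1+\delta,\delta A_{Y'}(w))\quad\text{for all $w$ exceptional over $Y'$.}
\end{equation}
Let $\Sigma$ be the set of those $w$ which either satisfy $\alpha(w)<1$, or are exceptional over $Y$ with $\alpha(w)<1+\delta$. It is finite by \eqref{eq_alpha}. We fix $Y'$ so that the elements of $\Sigma$ are smooth disjoint divisors on it.

Since $M+G$ is big and nef, there is an effective $P\sim_\Q M+G$ with $w(P)\le\delta^2A_{Y'}(w)/16$ for all $w$. Put
\[
\Theta=\sum_{w\in\Sigma}\min(\beta(w),\delta/2)\,w,\qquad B_{Y'}=\Delta^++\Theta+P .
\]
Then $B_{Y'}$ is big and $(Y',B_{Y'})$ is $\delta/4$-terminal.

Let $Y''$ be any model over $Y'$ such that $(Y'',B_{Y''})$ is $\delta/4$-terminal, possibly $Y'$ itself. On $Y''$, let $\Psi$ be the sum of $\Delta^-$ and of the strict transform of $\Theta$. We have $K_{Y''}+B_{Y''}\sim_\Q2G+\Psi-\sum w(P)\,w$, where the sum is over the divisors exceptional over $Y'$. For these, \eqref{eq_alpha} gives $\alpha(w)-1\ge\delta^2A_{Y'}(w)/2\ge2w(P)$. Hence
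\begin{equation}\label{eq_base}
2G+\tfrac12\Psi\le K_{Y''}+B_{Y''}\le2G+\Psi .
\end{equation}
Choose $W$ so that $\pi\colon W\to Y''$ is a morphism. We claim that, coefficientwise:
\begin{equation}\label{eq_compare}
\sum_{w\subset Y''}\beta(w)\,w\lesssim\Psi,\qquad \pi^*\Psi\lesssim E .
\end{equation}

For the first inequality, let $\beta(w)>0$, so that $w$ is exceptional over $Y$. If $\alpha(w)\ge1+\delta$, then $\beta(w)\le\alpha(w)\lesssim\alpha(w)-1$. Otherwise $w\in\Sigma$ and $\beta(w)\le2$, so $\beta(w)\lesssim\min(\beta(w),\delta/2)$.

For the second one, let $v|w$ be a divisor on $W$. If $w$ is a divisor on $Y''$, then
\[
v(\Psi)\le m_v\max(\alpha(w)-1,0)+m_v\beta(w)\le2e(v).
\]
Suppose that $w$ is exceptional over $Y''$. Then $w(\Delta^-)\le\alpha(w)$ because $(Y'',\Delta^+)$ is lc, and $w(\Theta)\le A_{Y'}(w)\le\alpha(w)/\delta$. So $v(\Psi)\lesssim m_v\alpha(w)\le a(v)$. Moreover $a(v)\ge1+\delta$ by \eqref{eq_alpha}, so $a(v)\lesssim e(v)$. This proves \eqref{eq_compare}, and also shows that
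\begin{equation}\label{eq_small}
e(v)\ge\delta\quad\text{whenever $\pi(v)$ has codimension at least two in $Y''$.}
\end{equation}

By \eqref{eq_E}, \eqref{eq_base} and \eqref{eq_compare}, we get
\begin{equation}\label{eq_pull}
\pi^*(K_{Y''}+B_{Y''})\lesssim K_W+B_W .
\end{equation}
A general member of a covering family of rational curves on $X$ avoids any given subset of codimension two. So the given families have $(K_W+B_W)$-degree at most $c$. Those which are not contracted by $\pi$ project to generating families of rational curves on $Y'$. Their $(K_{Y'}+B_{Y'})$-degree is $\lesssim1$, by \eqref{eq_pull} for $Y''=Y'$. The induction hypothesis thus applies to $(Y',B_{Y'})$. From now on, $Y''$, $T_Y$ and $C_0$ are the model, the divisor and the free curve which it provides, and $W$ maps to $Y''$.

\medskip
\textbf{Step 4}: We restrict the fibration to $C_0$.

Over the field of definition of $C_0$, consider $\pi_0\colon W_0=W\times_{Y''}C_0\to C_0$. The variety $W_0$ is smooth and connected, of dimension at most $d$. The pullback $B_0$ of $B_W$ has smooth support and coefficients at most $1-\epsilon$. The pullback of $E-\pi^*\sum\beta(w)w$ is an effective divisor $E_0$ which contains no whole fibre. By \eqref{eq_E}:
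\[
K_{W_0}+B_0\sim_\Q\pi_0^*G_0+E_0,\qquad
\deg G_0=2g(C_0)-2+\Big(\big(G-K_{Y''}+\textstyle\sum\beta(w)w\big)\cdot C_0\Big).
\]
We have $G-K_{Y''}\le B_{Y''}$ and $\sum\beta(w)w\lesssim K_{Y''}+B_{Y''}$ by \eqref{eq_base} and \eqref{eq_compare}. Property (ii) for $C_0$ then gives $\deg G_0\lesssim1$.

Over a dense open subset of $C_0$, the pullback of $X_1$ is a good minimal model of the klt pair $(W_0,B_0)$. By \cite[Theorem 1.1]{HX13}, this pair has a $\Q$-factorial good minimal model $(V,B_V)$ over $C_0$. Only components of $E_0$ are contracted. The generic fibre of $V$ is isomorphic in codimension one to the pullback of the generic fibre of $X_1$. So $B_V$ is big over $C_0$, and the image of $E_0$ in $V$ is vertical. This image is relatively nef and contains no whole fibre, hence it is zero. Therefore $K_V+B_V$ is $\Q$-linearly equivalent to the pullback of $G_0$, and $(V,B_V)\to C_0$ is a Fano type fibration with data bounded in terms of $d,\epsilon,c$.

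\medskip
\textbf{Step 5}: We construct $T$ and $C$.

When $Y$ is a point, we put $W_0=W$, $E_0=E$, $V=X_1$, $C_0=Y$ and $T_Y=0$. In all cases, apply Lemma~\ref{lem_extract} to $(V,B_V)\to C_0$, with $\eta<\min(\epsilon,\delta)$ depending only on $d,\epsilon,c$. Let $\mu\colon V'\to V$ be the result.

A divisor which is exceptional over $W_0$ has log discrepancy at least $1+\epsilon$ for $(V,B_V)$. So $W_0\dashrightarrow V'$ extracts no divisor. A component of the pullback to $W_0$ of a divisor $v\subset W$ has log discrepancy at most $1+e(v)$. So it is a divisor on $V'$ when $e(v)\le\eta$.

Let $T$ be the sum of the prime divisors $v\subset W$ such that $e(v)>\eta$ or $\pi(v)\subset T_Y$. By \eqref{eq_E} and \eqref{eq_pull}:
\[
T\le\eta^{-1}E+\pi^*T_Y\lesssim K_W+B_W .
\]
By \eqref{eq_small}, a prime divisor $v\not\subset T$ is horizontal or dominates a prime divisor $w\not\subset T_Y$, which meets $C_0$. Its pullback to $W_0$ is thus non-empty, and all its components are divisors on $V'$.

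The rank of $\Pic(W\setminus T)$ is at most the sum of three terms. The first is $\rk\Pic(Y''\setminus T_Y)$. The second is the rank of the Picard group of the generic fibre of $W\setminus T$. The third is $\sum_w\max(n_w-1,0)$, where $n_w$ is the number of divisors $v\not\subset T$ dominating $w$. The second term is at most the Picard number of $V'$, since $V'$ is $\Q$-factorial and its generic fibre over $C_0$ is rationally connected. So is the third, by Zariski's lemma for the fibres of $V'\to C_0$. This proves (i).

Finally, let $C$ be the generic curve cut out on $V'$ by hyperplanes of the embedding of Lemma~\ref{lem_extract}. It lies in the open set where $V'\dashrightarrow W_0$ is an open immersion, and the total space of these curves is smooth over this open set. Spreading out over the parameter space of $C_0$, we see that $C$ is a free curve on $W$. Its genus is bounded because its degree is. The number $(B_W\cdot C)$ is at most the degree of $\mu_*^{-1}B_V+\Exc(\mu)$. Since $C$ meets every divisor of $V'$, it meets every prime divisor $v\not\subset T$. This proves (ii).
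\end{proof}

\section{Application to degree growth}\label{sec_dyn}

\subsection{Pencils from critical divisors}

The use of logarithmic forms to produce a rational function goes back to Jouanolou \cite{Jou78}; see \cite{Can10} for rational maps. We need to control the degree of this function.

\begin{lem}\label{lem_pencil}
Let $W$ be a model and $L$ a semiample $\Q$-divisor on $W$ with $K_W+L\ge0$. Let $D$ be a reduced divisor which supports more than $d$ linearly independent numerically trivial divisors. Then there is a non-constant rational function whose polar divisor is $\le K_W+D+L$.
\end{lem}

\begin{proof}
The assumptions pass to a log resolution, with $D$ replaced by its reduced preimage, and the conclusion can be pushed forward. So we may assume that $D$ has simple normal crossings. The residue sequence gives $h^0(\Omega^1_W(\log D))>d$.

Let $\mathcal W\subset\Omega^1_W(\log D)$ be the saturation of the subsheaf generated by global sections, and let $s\le d$ be its rank. The wedge products of $s$ global sections span a subspace of $H^0(\det\mathcal W)$ of dimension at least two. Otherwise, by Cramer's rule, all global sections would be constant linear combinations of $s$ of them. It is therefore enough to prove that $\det\mathcal W\le K_W+D+L$.

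Choose a general $P\sim_\Q L$ such that $(W,D+P)$ is log smooth and lc. On a cover $q$ adapted to this pair, the orbifold cotangent bundle contains $q^*\Omega^1_W(\log D)$, and its first Chern class is $q^*(K_W+D+P)$. Since $K_W+D+P\ge0$, the theorem of Campana and P\u{a}un \cite[Theorem 1.3]{CP19} states that every quotient of this bundle has non-negative degree on $q^*\gamma$, for every movable curve class $\gamma$ on $W$. Applied to the quotient by the saturation of $q^*\mathcal W$, it gives $((K_W+D+L-\det\mathcal W)\cdot\gamma)\ge0$. We conclude by the duality between movable curves and pseudo-effective divisors \cite{BDPP13}.
\end{proof}

Let $T$ be a reduced divisor on a model $W$. Denote by $D_n$ the sum of the prime divisors $v\not\subset T$ such that, for some $1\le j\le n$, the map $f^j$ is not \'etale at the generic point of $v$ or sends it into $T$. With $R_j$ the ramification divisor of $f^j$ on $W$, we have
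\begin{equation}\label{eq_critical}
D_n\le\sum_{j=1}^n\big(R_j+(f^{j*}T)_W\big).
\end{equation}

\begin{lem}\label{lem_critical}
If $f$ has no \'etale model, then $D_n$ has at least $n$ components.
\end{lem}

\begin{proof}
The divisors $D_n$ increase with $n$. Suppose that $D_{n+1}=D_n$, and let $v$ be a prime divisor not contained in $T+D_n$. Then $f$ is \'etale at its generic point and $f(v)\not\subset T$. Moreover $f(v)\not\subset D_n$, since $v\not\subset D_{n+1}$. So the complement of $T+D_n$ is an \'etale model.
\end{proof}

\subsection{Proof of Theorems~\ref{thm_A} and~\ref{thm_B}}

If the degrees are bounded, then $\lambda=1$ and there is nothing to prove. Theorem~\ref{thm_affine} and Proposition~\ref{prop_criterion} deal with endomorphisms of affine varieties, and with maps having an \'etale model with $\Oc(U)\ne\kk$. We may therefore assume that $f$ has no \'etale model. Let $X$ be a model.

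Suppose first that $K_X\ge0$, and take $W=X$ and $T=0$. Then $R_j\le K_X$, so $D_n\le nK_X$. For $n$ large, Lemmas~\ref{lem_critical} and~\ref{lem_pencil} give a non-constant $\varphi$ whose polar divisor is $\le(n+1)K_X$. The same bound holds for all the functions $f^{j*}\varphi$, so $K_X$ is big by Lemma~\ref{lem_indep}. As $(f^{j*}K_X)_X\le K_X$ for all $j$, the degrees are bounded.

Suppose now that $K_X$ is not pseudo-effective. Fix $\rho$, and let $L$ be given by Lemma~\ref{lem_L} for an ample $H$. After changing the model, $L$ is a big and semiample $\Q$-divisor on $X$. We rescale it by a rational number so that $K_X+L$ is pseudo-effective and $K_X+\frac23L$ is not. By Lemma~\ref{lem_adjoint} and Proposition~\ref{prop_seshadri}.(ii), the class $N=K_X+2L$ satisfies conditions (i)--(iii) of Definition~\ref{defi_reduced} with a uniform constant. Let us check (iv).

Lemma~\ref{lem_mori} gives a covering family of rational curves with $(L\cdot\Gamma)\le3d$. The families $f^j(\Gamma)$ with $0\le j<d$ are generating by Lemma~\ref{lem_generate}. Their $L$-degree is at most $3d\rho^{d-1}$ and their $K_X$-degree is negative. Choose $B\sim_\Q L$ with smooth support and coefficients at most $1/2$, and apply Theorem~\ref{thm_rank}. We obtain $W$, $T$ and a uniform integer $r$.

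Put $N'=K_W+2L$. Since $B_W\le L$, we have $T\le rN'$. Since $K_W+L\ge0$, Lemma~\ref{lem_adjoint} applies on $W$ and gives
\[
(f^{j*}T)_W\le2r\rho^jN'.
\]
As $f^{j*}(K_W+L)\ge0$, we also have
\[
R_j\le K_W+(f^{j*}L)_W\le K_W+\rho^jL\le\rho^jN'.
\]
Take $n=r+d+1$ and $D=T+D_n$. By \eqref{eq_critical}, $D\le c_1N'$ with $c_1$ uniform. The quotient of $N^1(W)_\Q$ by the components of $T$ has dimension at most $r$, while $D_n$ has at least $n$ components. So $D$ supports more than $d$ independent numerically trivial divisors.

Lemma~\ref{lem_pencil} now gives a non-constant function whose polar divisor on $W$ is $\le K_W+D+L\le(c_1+1)N'$. Its polar divisor on $X$ is $\le(c_1+1)N$. Thus $N$ is $(\rho,c)$-reduced with $c$ uniform, and Proposition~\ref{prop_criterion} concludes the proof. \qed

\begin{rem}\label{rem_noetale}
If $U$ is an \'etale model, the sets of prime divisors of $U$ and of $X$ differ by finitely many valuations, and $f$ maps the first set to itself without ramification. So $f$ has no \'etale model if it ramifies along a valuation which has infinitely many iterated preimages among the divisors of $X$. Likewise, a birational map has no \'etale model if the number of divisors contracted by its iterates is unbounded.
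\end{rem}

\subsection{Dynamical spectrum}

\begin{prop}\label{prop_wellorder}
Fix $1\le i\le d$. The numbers $\lambda_i(f)$, where $f$ ranges over the untwisted maps of dimension $d$ as in Theorem~\ref{thm_A}, form a well-ordered subset of $\R$.
\end{prop}

\begin{proof}
For $i=d$ they are integers, so let $i<d$. Suppose that $\lambda_i(f_m)$ is strictly decreasing. Log-concavity of dynamical degrees gives $\lambda_i^{1/i}\le\lambda_1\le\lambda_i^{d-1}$, so $1<\lambda_1(f_m)\le\Lambda$ for some $\Lambda$. By Theorem~\ref{thm_B}, the $f_m$ are conjugate to members of finitely many families over schemes of finite type over $\Q$. In each family the sets $\{\lambda_i\le t\}$ are Zariski closed, by Xie's semicontinuity theorem \cite{Xie24}. This contradicts noetherianity.
\end{proof}

\subsection{Exceptional maps}

\begin{prop}\label{prop_exceptional}
Let $U$ be an \'etale model of $f$ and $X$ a smooth projective compactification of $U$. Let $V\subset N^1(X)_\R$ be the span of the prime divisors in $X\setminus U$. If $V$ contains no non-zero class of the closed cone of movable divisors, then \eqref{eq_silverman} holds.
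\end{prop}

\begin{proof}
The pullback of divisors on $U$ is functorial. So the map $\alpha\mapsto(f^{n*}\alpha)_X$ preserves $V$, and it induces on $N^1(X)_\R/V$ the $n$-th power of a fixed linear map $A$. Let $H$ be ample. The classes $(f^{n*}H)_X$ are movable. By assumption and compactness, the norm of a movable class is comparable to the norm of its image modulo $V$. Hence $\deg_H(f^n)\asymp\|A^nH\|$, and the Jordan form of $A$ gives the result.
\end{proof}

\begin{rem}
For twisted maps, the exception in Theorem~\ref{thm_A} is necessary. A discrete Painlev\'e equation with very general parameters is a twisted automorphism of a rational surface with quadratic degree growth (\cite{Sak01,Tak01}). Its only invariant nef classes are the multiples of $-K_X$, and none of them moves. So it is primitive.
\end{rem}

\section{Invariant fibrations}\label{sec_semi}

\subsection{Degree growth without resonance}

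Let $q\colon X\to Y$ be a morphism of models with connected fibres which is preserved by $f$, with $0<l=\dim Y<d$. Let $g$ and $h$ be the maps induced on $Y$ and on the geometric generic fibre. Fix ample divisors $H_X$ and $H_Y$, and view the second one as a class on $X$. Put
\[
a_n=\deg_{H_X}(f^n),\qquad b_n=\deg_{H_Y}(g^n),\qquad r_n=(f^{n*}H_X\cdot H_X^{d-l-1}\cdot H_Y^l).
\]
Up to a constant factor, $r_n$ is the degree of $h^n$. Since $H_Y$ is bounded by a multiple of $H_X$, both $b_n$ and $r_n$ are $O(a_n)$. The next inequality is a case of the submultiplicativity of mixed degrees \cite[\S7]{Dan20}. We include a short proof which covers twisted maps.

\begin{lem}\label{lem_mixed}
There is $C>0$ such that $a_{m+n}\le C(r_ma_n+b_na_m)$ for all $m,n\ge0$.
\end{lem}

\begin{proof}
For $t\ge1$, Siu's inequality for $f^{m*}H_X$ and $H_X+tH_Y$ gives
\[
f^{m*}H_X\le C_1\Big(r_m+\frac{a_m}{t}\Big)(H_X+tH_Y).
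\]
With $t=\max(1,a_m/r_m)$, we get $f^{m*}H_X\le C_2(r_mH_X+a_mH_Y)$. Pull this back by $f^n$ and intersect with $H_X^{d-1}$. The result follows, since $g^{n*}H_Y\le C_3b_nH_Y$ by Siu's inequality on $Y$.
\end{proof}

\begin{prop}\label{prop_nonresonant}
We have $\lambda_1(f)=\max(\lambda_1(g),\lambda_1(h))$. Suppose that $\lambda_1(g)\ne\lambda_1(h)$, and that the one of $g,h$ with the larger dynamical degree satisfies \eqref{eq_silverman}. Then $f$ satisfies \eqref{eq_silverman} with the same exponent.
\end{prop}

\begin{proof}
Lemma~\ref{lem_mixed} is symmetric in the sequences $b$ and $r$. Suppose for instance that $b_n=o(\mu^n)$ and $r_m=O(m^\ell\mu^m)$ for some $\mu\ge1$ and $\ell\ge0$. Fix $n\ge1$ with $Cb_n\le\mu^n/2$. Then
\[
a_{m+n}\le\tfrac12\mu^na_m+O(m^\ell\mu^m),
\]
so $a_m=O(m^\ell\mu^m)$. Taking any $\mu>\max(\lambda_1(g),\lambda_1(h))$ gives the first assertion, which is the product formula for $\lambda_1$. Taking $\mu$ equal to this maximum gives the second.
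\end{proof}

\subsection{Proof of Theorem~\ref{thm_C}}

By Proposition~\ref{prop_nonresonant}, $\lambda_1(f)$ is the largest dynamical degree of a primitive factor. Suppose that it is attained by only one factor, and that this factor is not exceptional. By Theorem~\ref{thm_A}, this factor satisfies \eqref{eq_silverman} with $\ell=0$. At each step of the decomposition leading to it, the piece which contains it has a strictly larger dynamical degree than the other piece. Applying Proposition~\ref{prop_nonresonant} at each of these steps, we find that $\deg_H(f^n)/\lambda_1(f)^n$ is bounded. \qed

\end{document}
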